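\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\title{Equidistribution of Friable Integers in $\Gamma\backslash PSL_2(\mathbb{R})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
This paper shows that for any lattice $\Gamma$, every non-periodic horocycle orbit in $\Gamma\backslash PSL_2(\mathbb{R})$ equidistributes along the integers $n\le N$ with no prime factor above $y$, uniformly for $(\log N)^A\le y\le N$. At the lower end there are only $N^{1-1/A+o(1)}$ such times. If the quotient has a cusp, the range is optimal up to the value of $A=A(\Gamma)$. The proof combines Harper's restriction theorem with bilinear estimates for horocycle orbits. The key step is a polynomial bound for twisted integrals along two horocycles at once, which needs no arithmeticity.
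\end{abstract}
\maketitle

\section{Introduction}
\subsubsection*{General Introduction}
Fix a lattice $\Gamma$ in $G=PSL_2(\mathbb{R})$ and let $\mu_X$ be the invariant probability measure on $X=\Gamma\backslash G$. We use the matrices
\[
h(t):=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad
a(s):=\begin{pmatrix}s^{1/2}&0\\0&s^{-1/2}\end{pmatrix},\quad
v(c):=\begin{pmatrix}1&0\\c&1\end{pmatrix}.
\]
Call $x\in X$ periodic if $xh(t)=x$ for some $t>0$. For all other $x$, the sequence $xh(n)$ equidistributes with respect to $\mu_X$, by a theorem of Dani and Smillie \cite{ds}. This is expected to remain true, still for \emph{every} non-periodic $x$, if $n$ is restricted to a thin set of arithmetic origin. The best known instances are the conjectures of Margulis on primes \cite{margulis} and of Shah on polynomial values \cite{shah}.

This paper answers the corresponding question for the friable (or smooth) integers. Let $P^+(n)$ be the largest prime factor of $n$ and set
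\[
S(N,y):=\{n\le N: P^+(n)\le y\},\qquad \Psi(N,y):=|S(N,y)|.
\]
These sets can be far thinner than the primes, as $\Psi(N,(\log N)^A)=N^{1-1/A+o(1)}$ for fixed $A\ge1$. Our main theorem allows for multiplicative weights.

\begin{theorem}\label{main}
For every lattice $\Gamma\subset PSL_2(\mathbb{R})$ there is a constant $A$ with the following property. If $x\in X$ is non-periodic and $f\in C_c(X)$, then
\[
\frac1{\Psi(N,y)}\sum_{n\in S(N,y)}\chi(n)\left(f(xh(n))-\int f\,d\mu_X\right)\longrightarrow0
\]
as $N\to\infty$, uniformly in $(\log N)^A\le y\le N$ and in all multiplicative functions $\chi$ with $|\chi|\le1$.
\end{theorem}

Denote by $\nu_{x,N,y}$ the average of the point masses $\delta_{xh(n)}$ over $n\in S(N,y)$.

\begin{corollary}\label{cor}
Let $x$ be non-periodic. Then $\nu_{x,N,y}\to\mu_X$ weakly as $N\to\infty$ with $(\log N)^A\le y\le N$. In particular, the points $xh(n)$ with $P^+(n)\le(\log n)^{A+1}$ are dense in $X$.
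\end{corollary}

A lower bound of this shape on $y$ cannot be avoided.

\begin{prop}\label{sharp}
Let $X$ be non-compact and let $y=y(N)\to\infty$ with $y\le(\log N)^{1+o(1)}$. For a residual set of non-periodic points $x$, the point mass $\delta_x$ is a weak limit of a subsequence of $\nu_{x,N,y(N)}$.
\end{prop}

Our $A$ is not explicit. We do not know whether every $A>1$ is admissible, nor whether Proposition \ref{sharp} has an analogue for compact $X$.

The main dynamical input may be useful elsewhere. Let $\dist(\Gamma g)$ be the distance between $\Gamma g.i$ and $\Gamma i$ in $\Gamma\backslash\mathbb{H}$ and put
\[
r(x,T):=T\exp\big(-\dist(xa(T))\big).
\]
Let $\|f\|$ be the largest supremum norm among $f$ and its derivatives of order at most $4$ along a fixed basis of the Lie algebra of $G$.

\begin{theorem}\label{twisted}
There is $\kappa\in(0,\frac12)$ such that for all $x_1,x_2\in X$, $T>0$, $\xi\neq0$ and $f_1,f_2\in C^4(X)$,
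\[
\left|\frac1T\int_0^Tf_1(x_1h(t))f_2(x_2h(t))e(\xi t)\,dt\right|\ll\left(1+|\xi|^{-1}\right)R^{-\kappa}\|f_1\|\|f_2\|,
\]
where $R=\min(r(x_1,T),r(x_2,T))$. Both $\kappa$ and the implied constant depend only on $\Gamma$.
\end{theorem}

Nothing is assumed about the position of $x_1$ relative to $x_2$. The orbit of $(x_1,x_2)$ need not be anywhere near equidistributed in $X\times X$.

\subsubsection*{Relation to Previous Papers}
The indicator function of the $y$-friable integers is multiplicative. The bilinear criterion with which Bourgain, Sarnak and Ziegler proved M\"obius disjointness of horocycle flows \cite{bsz} therefore applies to it, with an error term $o(N)$. This is sufficient for $y\ge N^c$ with $c>0$ fixed, where $S(N,y)$ has positive density.

For smaller $y$, results were known for rotations and nilsystems. La Bret\`eche and Tenenbaum proved a friable version of Daboussi's theorem \cite{tk}, Harper bounded exponential sums over $S(N,y)$ for $y$ as small as a power of $\log N$ \cite{harper}, and Matthiesen and Wang treated nilsequences in such a range \cite{mw}.

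For horocycles, Venkatesh obtained equidistribution at the times $n^{1+\gamma}$ for small $\gamma$ and compact $X$ \cite{venkatesh}, and Streck removed the compactness assumption \cite{streck2}. Venkatesh's method rests on twisted integrals along one horocycle, which is the case $f_1=1$ of Theorem \ref{twisted}. Sharper bounds for these are in \cite{tv} and \cite{fft}.

Closest to this paper is the work of Forni, Kanigowski and Radziwi\l\l\ \cite{fkr}. They proved equidistribution along products of two primes for cocompact arithmetic lattices and for the modular group. Their bilinear estimates come from the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang on $X\times X$ \cite{lmw}, which is an alternative source of such estimates when $\Gamma$ is arithmetic. We use no equidistribution statement on $X\times X$.

Badly distributed orbit segments are handled by comparing them with closed horocycles. This technique is due to Sarnak and Ubis for $PSL_2(\mathbb{Z})$ \cite{su} and to Streck for general lattices \cite{streck}.

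\subsubsection*{Strategy}
Most friable $n$ factor as $mk$ with $m$ of a size that we may prescribe. This leads to the correlations $\sum_kf(xh(mk))\overline{f(xh(m'k))}$. Theorem \ref{twisted} replaces the sum over $k$ by an integral, and the integrals are small on average over $m,m'$ by Mellin analysis.

The saving is a power of $r(x,N)$, which can grow arbitrarily slowly, whereas the density of $S(N,y)$ can be a negative power of $N$. However, when $r(x,N)$ is small, the orbit follows short closed horocycles and has a short Fourier expansion. Harper's theorem then lets us pay a small power of the length of this expansion instead of the inverse density.

For Theorem \ref{twisted} we use the shearing of nearby orbits along the flow, as Ratner does in \cite{ratner83}. A large twisted integral would make one orbit segment correlate with many almost orthogonal functions, which Bessel's inequality forbids.

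\subsubsection*{Structure of this paper}
Section 2 reduces sums over $S(N,y)$ to bilinear sums and derives Corollary \ref{cor} from Theorem \ref{main}. Section 3 collects the known facts about horocycles that we need. Theorem \ref{twisted} is proved in Section 4 and applied to bilinear sums in Section 5. Section 6 contains the proofs of Theorem \ref{main} and Proposition \ref{sharp}.

\subsubsection*{Notation}
We write $e(t)=\exp(2\pi it)$, and $g.z$ for the action of $G$ by M\"obius transformations. The symbols $\ll$ and $O$ have their usual meaning, and $U\asymp V$ stands for $U\ll V\ll U$. All constants may depend on $\Gamma$. The least prime factor of $n$ is $P^-(n)$, with $P^-(1)=\infty$ and $P^+(1)=1$. The $q$-fold divisor function is $\tau_q$.

For a finitely supported $F:\mathbb{Z}\to\mathbb{C}$, set $\widehat F(\theta)=\sum_nF(n)e(-n\theta)$ and $\|F\|_W=\int_0^1|\widehat F|$. A function on $\mathbb{R}$ is restricted to $\mathbb{Z}$ before this norm is taken.

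\section{Properties of Friable Integers}\label{sec:friable}
Let $\alpha=\alpha(N,y)>0$ be the solution of $\sum_{p\le y}\log p/(p^\alpha-1)=\log N$ and put $u=\log N/\log y$. Hildebrand and Tenenbaum \cite{ht} showed that
\[
\alpha=1-\frac{\log(u\log(u+1))+O(1)}{\log y}\qquad(\log N<y\le N).
\]
In this range we thus have
\begin{equation}\label{alpha}
1-\alpha=\frac{\log\log N}{\log y}+o(1),\qquad \alpha\le1+O\left(\frac1{\log y}\right).
\end{equation}
By Th\'eor\`eme 2.4(i) of \cite{bt},
\begin{equation}\label{local}
\Psi(N/d,y)\ll d^{-\alpha}\Psi(N,y)\qquad(d\ge1,\ 2\le y\le N).
\end{equation}
We quote two more results.

\begin{lemma}[Friable Tur\'an--Kubilius inequality \cite{tk}]\label{tk}
Let $\log N<y\le N$ and let $\phi$ be additive. With $\pi(p^j)=(1-p^{-\alpha})p^{-j\alpha}$,
\[
\frac1{\Psi(N,y)}\sum_{n\in S(N,y)}\Big|\phi(n)-\sum_{p^j\in S(N,y)}\pi(p^j)\phi(p^j)\Big|^2\ll\sum_{p^j\in S(N,y)}\pi(p^j)|\phi(p^j)|^2.
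\]
\end{lemma}

\begin{theorem}[Theorem 2 in \cite{harper}]\label{harper}
For each $p>2$ there is $C_p$ such that for large $K$, $(\log K)^{C_p}\le y\le K$ and $|b_k|\le1$,
\[
\int_0^1\Big|\sum_{k\in S(K,y)}b_ke(k\theta)\Big|^pd\theta\ll_p\frac{\Psi(K,y)^p}K.
\]
\end{theorem}

It is important that no logarithm is lost here. We use the theorem in dual form.

\begin{lemma}\label{dual}
For $0<\eps\le\frac12$ there is $A_0(\eps)$ such that for large $K$, $y\ge(\log K)^{A_0(\eps)}$ and any finitely supported $H:\mathbb{Z}\to\mathbb{C}$,
\[
\frac1{\Psi(K,y)}\sum_{k\in S(K,y)}|H(k)|\ll_\eps\|H\|_W^\eps\Big(\frac1K\sum_k|H(k)|^2\Big)^{\frac{1-\eps}2}.
\]
\end{lemma}
\begin{proof}
We may assume $y\le K$. For suitable $|b_k|=1$, the sum on the left equals $\int_0^1\widehat H(\theta)\sum_{k\in S(K,y)}b_ke(k\theta)\,d\theta$. Apply H\"older's inequality and Theorem \ref{harper} with $1/p=(1-\eps)/2$. The conjugate exponent $p'$ satisfies $\|\widehat H\|_{p'}\le\|\widehat H\|_1^\eps\|\widehat H\|_2^{1-\eps}$.
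\end{proof}

Splitting $\mathbb{R}/\mathbb{Z}$ at distance $1/L$ from $0$ and using Cauchy--Schwarz on both parts gives
\begin{equation}\label{wiener}
\|H\|_W\ll L^{-1/2}\|H\|_{\ell^2}+L^{1/2}\|H(\cdot+1)-H\|_{\ell^2}\qquad(L\ge1).
\end{equation}
So an interval $J$ of length $\delta N$ has a trapezoidal majorant with $\|H\|_W\ll1$. For fixed $\delta$, large $N$ and $y\ge(\log N)^{A_0(1/2)}$, Lemma \ref{dual} then shows
\begin{equation}\label{short}
|S(N,y)\cap J|\ll\delta^{1/4}\Psi(N,y)
\end{equation}
with an absolute constant.

We now factor friable integers. Fix $B\ge5$ and let $M_0=M_0(N)\to\infty$ with $M_0^B\le N^{1/2}$. Given $n>M_0$, multiply the prime powers $p^j\,\|\,n$ in increasing order of $p$ and stop as soon as the product exceeds $M_0$. Call this product the \emph{head} of $n$. Let $S^*$ be the set of $n\in S(N,y)$ with $n>M_0$ whose head is at most $M_0^B$.

\begin{lemma}\label{head}
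For $(\log N)^8\le y\le N$ we have, with an absolute constant,
\[
\frac{|S(N,y)\setminus S^*|}{\Psi(N,y)}\ll\frac{\min(1,M_0^{\alpha-1})}{\log B}+o(1).
\]
\end{lemma}
\begin{proof}
By \eqref{alpha}, $\alpha\ge\frac34$ for large $N$. The integers $n\le M_0$ are negligible by \eqref{local}. Put $P=M_0^{(B-1)/2}$. If the head of $n$ exceeds $M_0^B$, its last prime power $p^j$ exceeds $P^2$. By \eqref{local}, the proportion of $n$ for which this happens with $p\le P$ is $\ll P^{1-2\alpha}=o(1)$.

If $p>P$, then $y>P$ and $n$ has no prime factor in $(M_0,P]$. Apply Lemma \ref{tk} to the number of primes in $(M_0,P]$ that divide $n$ exactly once. Chebyshev's inequality bounds the proportion of such $n$ by $O(1/\Sigma)$, where $\Sigma=\sum_{M_0<p\le P}p^{-\alpha}$. By \eqref{alpha} and Mertens' theorem, $\Sigma\gg\max(1,M_0^{1-\alpha})\log B$.
\end{proof}

For $F$ supported in $[1,N]$ and $M\ge1$, define the seminorm
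\begin{equation}\label{seminorm}
[F]_M:=\sup_{|b_m|\le1}\bigg(\frac MN\sum_{k\ge1}\Big|\frac1M\sum_{M<m\le2M}b_mF(mk)\Big|^2\bigg)^{1/2}.
\end{equation}

\begin{prop}\label{criterion}
For $B\ge5$ and $0<\eta<1$ there is $A_1(B,\eta)$ with the following property. Let $(\log N)^{A_1}\le y\le N$, and let $F$ be supported in $[1,N]$ with
\begin{equation}\label{hyp}
\|F\|_W\ll M_0^{1/\eta},\qquad [F]_M\ll M_0^{-\eta}\quad(M_0\le M\le M_0^B).
\end{equation}
Then for large $N$ and all multiplicative $|\chi|\le1$,
\[
\sum_{n\in S^*}\chi(n)F(n)\ll M_0^{-\eta/2}\Psi(N,y).
\]
The constant depends only on $B$, $\eta$ and the constants in \eqref{hyp}.
\end{prop}
\begin{proof}
Let $\mathcal M$ be the set of $y$-friable $m\in(M_0,M_0^B]$ that equal their own head. The elements of $S^*$ are exactly the products $mk\le N$ with $m\in\mathcal M$, $P^+(k)\le y$ and $P^+(m)<P^-(k)$, and this representation is unique. Moreover, $\chi(mk)=\chi(m)\chi(k)$. The condition $mk\le N$ is enforced by the support of $F$.

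Restrict to one of $O(\log M_0)$ ranges $M<m\le2M$, so that $k\in S(N/M,y)$. With $z=\min(P^-(k)-1,2M)$,
\[
1_{P^+(m)<P^-(k)}=\int_0^1e(\theta P^+(m))\sum_{1\le l\le z}e(-l\theta)\,d\theta.
\]
Independently of $k$, the inner sum is bounded by $\min(2M,|\sin\pi\theta|^{-1})$, whose integral is $O(\log M)$. So the range contributes
\[
\ll M\log M\sup_{|b_m|\le1}\sum_{k\in S(N/M,y)}|H(k)|,\qquad H(k)=\frac1M\sum_{M<m\le2M}b_mF(mk).
\]
The formula $F(mk)=\int_0^1\widehat F(\theta)e(mk\theta)\,d\theta$ shows that $\|F(m\,\cdot)\|_W\le\|F\|_W$. Hence $\|H\|_W\ll M_0^{1/\eta}$.

Take $\eps=\eta^2/8$ and $A_1=\max(A_0(\eps),16B/\eta)$. By \eqref{alpha}, $1-\alpha\le2/A_1$ for large $N$. Lemma \ref{dual} and \eqref{local} bound the contribution of the range by
\[
\ll M^{1-\alpha}(\log M)M_0^{\eps/\eta-\eta(1-\eps)}\Psi(N,y)\ll M_0^{-5\eta/8}(\log M_0)\Psi(N,y).
\]
Summing over the ranges gives the claim.
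\end{proof}

We close the section by deducing the corollary.

\begin{proof}[Proof of Corollary \ref{cor}, assuming Theorem \ref{main}]
Take $\chi=1$. Since $\mu_X$ is a probability measure, convergence against $C_c(X)$ implies weak convergence. For the density statement, let $y=(\log N)^A$. The integers $n\le\sqrt N$ are negligible by \eqref{local}, and all others satisfy $y\le(\log n)^{A+1}$ once $N$ is large.
\end{proof}

\section{Basics of the Horocycle Flow}\label{sec:basics}
Matrix multiplication gives $h(\lambda t)=a(\lambda)h(t)a(\lambda)^{-1}$. It also gives, for $g\in G$ with bottom row $(c,d)$ and $D=ct+d\neq0$,
\begin{equation}\label{bruhat}
gh(t)=h(g.t)\,a(D^{-2})\,v(c/D).
\end{equation}
Since $|\dist(xa(\lambda))-\dist(x)|\le|\log\lambda|$, we have
\begin{equation}\label{rprop}
r(x,T)\le T,\qquad r(x,T)\le r(x,\lambda T)\le\lambda^2r(x,T)\quad(\lambda\ge1).
\end{equation}
If $x$ is non-periodic, then $xa(T)$ returns to a fixed compact set for arbitrarily large $T$ (Lemma 11.29 in \cite{ew}). By monotonicity, $r(x,T)\to\infty$.

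For each cusp fix a scaling matrix $\sigma\in G$, so that $\sigma h(1)\sigma^{-1}$ generates the stabilizer of the cusp in $\Gamma$. If $\dist(z)$ is large enough, then for one of these $\sigma$ we can write
\begin{equation}\label{cusp}
z=\Gamma\sigma g,\qquad \mathrm{Im}(g.i)\asymp e^{\dist(z)};
\end{equation}
see Lemma 4.1 in \cite{streck}. In particular, $\mu_X\{\dist>\log Y\}\ll1/Y$.

We use effective equidistribution, due to Burger \cite{burger} for compact $X$ and to Str\"ombergsson (Theorem 1 in \cite{strom}) otherwise, together with Ratner's rate of mixing \cite{ratner87}.

\begin{theorem}\label{effective}
There is $\beta\in(0,\frac12)$ such that for all $f\in C^4(X)$, $x\in X$ and $T>0$,
\begin{equation}\label{equi}
\left|\frac1T\int_0^Tf(xh(t))\,dt-\int f\,d\mu_X\right|\ll\|f\|\,r(x,T)^{-\beta}.
\end{equation}
If $\int f\,d\mu_X=0$, then moreover
\begin{equation}\label{mix}
\int f(zh(s))\overline{f(z)}\,d\mu_X(z)\ll\|f\|^2(1+|s|)^{-\beta}.
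\end{equation}
\end{theorem}

Right translation by $a(U)$, $U\ge1$, increases $\|f\|$ by a factor $O(U^4)$. For $h(s)$ the factor is $O((1+|s|)^8)$.

\begin{lemma}\label{windows}
For $U,Y\ge1$, the proportion of $t\in[0,T]$ with $\dist(xh(t)a(U))>\log Y$ is $O(Y^{-1}+U^4r(x,T)^{-\beta})$.
\end{lemma}
\begin{proof}
Convolve the indicator function of $\{\dist>\log Y-1\}$ on the right with a fixed smooth probability density supported near the identity of $G$. The result $\varphi$ is non-negative, equals $1$ on $\{\dist>\log Y\}$, and satisfies $\|\varphi\|\ll1$ and $\int\varphi\,d\mu_X\ll1/Y$. Apply \eqref{equi} to $z\mapsto\varphi(za(U))$.
\end{proof}

With $Y=U^{1/2}$, the lemma bounds the proportion of $t$ with $r(xh(t),U)<U^{1/2}$.

\section{Twisted Integrals along Two Horocycles}\label{sec:twisted}
\begin{proof}[Proof of Theorem \ref{twisted}]
Split each $f_i$ into its mean and a function of mean zero. The product of the two means contributes $O(\|f_1\|\|f_2\|/(T|\xi|))$. By symmetry we may therefore assume $\int f_2\,d\mu_X=0$. We also normalize $\|f_1\|,\|f_2\|\le1$.

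Suppose that no $\kappa$ works. Then for every integer $q$ there is an example in which the average exceeds $q(1+|\xi|^{-1})R^{-1/q}$ in modulus. The average is at most $1$, so $R>q^q$. It is also $O(1/|\xi|)$, by integration by parts. Put $\delta=R^{-2/q}$ and let $q\to\infty$. Then
\[
R\to\infty,\qquad\delta\to0,\qquad\delta=R^{-o(1)},\qquad\delta\le|\xi|\le\delta^{-1}.
\]
After multiplying $f_1$ by a constant of modulus one, the real part $\gamma(t)$ of the integrand satisfies $\int_0^T\gamma\ge4\delta T$. Set
\[
J=\lceil50/\beta\rceil,\qquad K=\lfloor R^{\beta/(100J)}\rfloor,\qquad L_0=K^J,\qquad L_1=K^{10J}.
\]
Note that $K$ exceeds any fixed power of $1/\delta$ and that $L_1^{10}\le R^\beta$.

\smallskip
\emph{Step 1: Times from which all segments are biased.}
We use the rising sun argument. Let $\Lambda(t)=\int_0^t(\gamma-\delta)$ and $\Lambda_-(t)=\min_{[t,T]}\Lambda$. The function $\Lambda_-$ is Lipschitz and increases by at least $3\delta T$ on $[0,T]$. It is locally constant outside $\{\Lambda=\Lambda_-\}$, and its derivative is at most $1$ almost everywhere on that set. Hence the set has measure at least $3\delta T$. Its elements $t$ satisfy
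\begin{equation}\label{biased}
\left|\frac1L\int_0^Lf_1(x_1h(t+u))f_2(x_2h(t+u))e(\xi u)\,du\right|\ge\delta\qquad(0<L\le T-t).
\end{equation}
By Lemma \ref{windows}, after discarding a set of measure $O(\delta^2T)$ we also have
\begin{equation}\label{goodtimes}
t\le T-L_1,\qquad\dist(x_ih(t))\le2\log\frac1\delta,\qquad r(x_2h(t),L_0)\ge L_0^{1/2}.
\end{equation}
Let $\Omega=\{v(c)a(e^s)h(b):|c|,|s|,|b|\le1\}$. The region $\{\dist\le2\log(1/\delta)\}$ is covered by $\delta^{-O(1)}$ sets $p\Omega$ with $p$ in the region. So there are such points $p_1,p_2$ and a set $\mathcal T$ of measure at least $R^{-o(1)}T$ on which \eqref{biased} and \eqref{goodtimes} hold and
\[
x_ih(t)=p_i\,v(c_i(t))\,a(e^{s_i(t)})\,h(b_i(t)),\qquad|c_i|,|s_i|,|b_i|\le1.
\]
We fix one such representation for each $t\in\mathcal T$ and $i=1,2$.

\smallskip
\emph{Step 2: A scale at which the segments branch.}
For $L$ a power of $K$, tile $\mathbb{R}^4$ by the standard grid of boxes with sides $L^{-2},L^{-1},L^{-2},L^{-1}$. Call these $L$-boxes. The grids are nested. Let $\mathcal N(L)$ be the number of $L$-boxes containing $(c_1,s_1,c_2,s_2)(t)$ for some $t\in\mathcal T$. Trivially $\mathcal N(L_0)\ll L_0^6$.

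An $L_1$-box confines $x_1h(t)$ to the part of $p_1\Omega$ in which $c$ lies in an interval of length $L_1^{-2}$. Take a smooth majorant of the corresponding subset of $G$ and sum it over $\Gamma$. As $\dist(p_1)\le2\log(1/\delta)$, at most $\delta^{-O(1)}$ translates overlap at any point. This gives a majorant $\varphi$ on $X$ with $\int\varphi\,d\mu_X\ll L_1^{-2}$ and $\|\varphi\|\le R^{o(1)}L_1^8$. By \eqref{equi}, the times belonging to one $L_1$-box lie in a set of measure at most $R^{o(1)}L_1^{-2}T$. Therefore
\[
\mathcal N(L_1)\ge R^{-o(1)}L_0^{20}\ge K^{9J}\mathcal N(L_0).
\]
It follows that $\mathcal N(L)\ge K\mathcal N(L/K)$ for some $L=K^j$ with $J<j\le10J$. So one $(L/K)$-box contains at least $K$ occupied $L$-boxes.

Put $n=\lceil\delta^{-3}\rceil$, $Y_0=\delta^{-6/\beta}$ and $Y=Y_0^2\delta^{-7}$. Since $nY^4=o(K)$, a greedy selection gives times $t_1,\dots,t_n\in\mathcal T$ belonging to this $(L/K)$-box for which the vectors
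\begin{equation}\label{separated}
(L^2c_1,Ls_1,L^2c_2,Ls_2)(t_k),\qquad1\le k\le n,
\end{equation}
are pairwise at distance at least $Y$.

\smallskip
\emph{Step 3: Shearing.}
Let $z_i=p_iv(c_i(t_1))a(e^{s_i(t_1)})$ and $\phi_i(u)=f_i(z_ih(u))$. Then
\[
x_ih(t_k)=z_i\,v(C_{ik})\,a(e^{S_{ik}})\,h(b_i(t_k)),
\]
where
\[
C_{ik}=e^{s_i(t_1)}(c_i(t_k)-c_i(t_1))\ll\frac{K^2}{L^2},\qquad S_{ik}=s_i(t_k)-s_i(t_1)\ll\frac KL.
\]
Apply \eqref{bruhat} to $g=v(C_{ik})a(e^{S_{ik}})$ and $t=u+b_i(t_k)$ with $0\le u\le L$. The last two factors in \eqref{bruhat} are within $O(K^2/L)$ of the identity, and
\[
g.t=\frac{e^{S_{ik}}t}{1+C_{ik}e^{S_{ik}}t}=u+\psi_{ik}(u)+O\left(\frac{K^4}L\right),
\]
with $\psi_{ik}(u):=b_i(t_k)+S_{ik}u-C_{ik}u^2$. Thus
\[
f_i(x_ih(t_k+u))=\phi_i(u+\psi_{ik}(u))+O(K^4/L).
\]
On $[-L,2L]$ we have $\psi_{ik}\ll K^2$ and $\psi_{ik}'\ll K^2/L$.

Insert this into \eqref{biased} and take $u+\psi_{1k}(u)$ as the new variable. The endpoints move by $O(K^2)$, the Jacobian is $1+O(K^2/L)$, and evaluating $\psi_{ik}$ at the new variable instead of the old one changes it by $O(K^4/L)$. The total error is $O(K^4/(\delta L))=o(\delta)$. With $\rho_k=\psi_{2k}-\psi_{1k}$ we obtain
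\begin{equation}\label{correlate}
\left|\frac1L\int_0^L\phi_1(u)V_k(u)\,du\right|\ge\frac\delta2,\qquad V_k(u):=\phi_2(u+\rho_k(u))\,e(-\xi\psi_{1k}(u)).
\end{equation}

\begin{claim}\label{orth}
For $k\neq l$ we have $\frac1L\int_0^LV_k\overline{V_l}\ll\delta^3$.
\end{claim}

Let us first finish the proof assuming the claim. Sum \eqref{correlate} over $k$ and apply Cauchy--Schwarz. For suitable $|\zeta_k|=1$,
\[
\frac{n\delta}2\le\bigg(\frac1L\int_0^L\Big|\sum_k\zeta_kV_k\Big|^2\bigg)^{1/2}\ll(n+n^2\delta^3)^{1/2}\ll n\delta^{3/2}.
\]
This is impossible as $\delta\to0$.

\smallskip
\emph{Step 4: Proof of Claim \ref{orth}.}
Cut $[0,L]$ into $K^3$ equal intervals. On each of them $\rho_k,\rho_l,\xi\psi_{1k},\xi\psi_{1l}$ vary by $O(1/(\delta K))$, and we replace them by constants. We then have to integrate
\[
z\mapsto f_2(zh(\rho_k))\overline{f_2(zh(\rho_l))}
\]
along a piece of the horocycle through $z_2$. This function has norm $O(K^{16})$. Its mean is $\mathcal C(\rho_k-\rho_l)$, where $\mathcal C(s)=\int f_2(zh(s))\overline{f_2(z)}\,d\mu_X$ is bounded and Lipschitz.

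Write the integral over the piece as a difference of two integrals starting at $0$. Their lengths $U$ are either $0$ or in $[L_0/K^3,L]$. In the latter case, \eqref{rprop} and \eqref{goodtimes} give $r(z_2,U)\gg K^{J/2-6}$. By \eqref{equi} and the choice of $J$, replacing the functions by their means changes $\frac1L\int_0^LV_k\overline{V_l}$ by
\[
\ll K^3K^{16}K^{-\beta(J/2-6)}\le K^{-1}.
\]
Therefore
\begin{equation}\label{inner}
\frac1L\int_0^LV_k\overline{V_l}=\int_0^1\mathcal C(P(u))\,e(-\xi Q(u))\,du+O\left(\frac1{\delta K}\right),
\end{equation}
where $P(u)=(\rho_k-\rho_l)(Lu)$ and $Q(u)=(\psi_{1k}-\psi_{1l})(Lu)$ are polynomials of degree at most two. Write $\langle P\rangle$ for the largest modulus of a non-constant coefficient of $P$. The separation of the vectors \eqref{separated} gives $\langle P\rangle+\langle Q\rangle\gg Y$.

If $\langle P\rangle\ge Y_0$, then $|P|\ge Y_0^{1/2}$ outside a subset of $[0,1]$ of measure $O(Y_0^{-1/4})$. By \eqref{mix}, the integral in \eqref{inner} is $O(Y_0^{-\beta/2})=O(\delta^3)$.

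If $\langle P\rangle<Y_0$, then $\langle Q\rangle\gg Y$, and $\mathcal C\circ P$ has total variation $O(Y_0)$. By van der Corput's lemma, the integral of $e(-\xi Q)$ over any subinterval of $[0,1]$ is $O((\delta Y)^{-1/2})$. Integration by parts bounds the integral in \eqref{inner} by $O(Y_0(\delta Y)^{-1/2})=O(\delta^3)$. This proves the claim and the theorem.
\end{proof}

\section{Bilinear Sums along Horocycles}\label{sec:bilinear}
In this section we verify \eqref{hyp} for horocycle orbits. The value of $M_0$ is adapted to the orbit.

\begin{prop}\label{bilinear}
For $B\ge5$ there is $\eta=\eta(\Gamma,B)\in(0,1)$ with the following property. For each non-periodic $x$ and large $N$ there are a set $Z_N\subset\mathbb{R}$ of at most three points and a number $M_0=M_0(N)$, with $M_0\to\infty$ and $M_0^B\le N^{1/2}$, such that:

Let $f$ be smooth with $\|f\|<\infty$ and $\int f\,d\mu_X=0$. Let $w$ be a real smooth function supported in a closed interval $I\subset[0,1]$ and let $\delta>0$. For all large $N$ such that $I$ has distance at least $\delta$ from $Z_N$, there is a function $F_1$ supported in $[1,N]$ that satisfies \eqref{hyp} and
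\[
\sup_t|F_1(t)-w(t/N)f(xh(t))|=o(1).
\]
\end{prop}

Throughout the section, constants may depend on $B,f,w,\delta$. Exponents may only depend on $\Gamma$ and $B$. We always put $0\in Z_N$, so that $t\asymp N$ on $NI$, and we write
\[
F(t):=w(t/N)f(xh(t)),\qquad r:=r(x,N).
\]
Recall that $r\to\infty$. Define $[\,\cdot\,]^*_M$ as in \eqref{seminorm}, with the sum over $k$ replaced by an integral over $k>0$. On functions supported in $[1,N]$, both seminorms are bounded by a multiple of the supremum norm.

\begin{lemma}\label{poisson}
For $1\le M\le r^{\kappa/4}$ we have $[F]_M\le[F]_M^*+O(M^{-1/2})$.
\end{lemma}
\begin{proof}
Let $M<m,m'\le2M$ and $\lambda=m'/m$. By Poisson summation,
\[
\sum_kF(mk)\overline{F(m'k)}=\sum_{\ell\in\mathbb{Z}}E_\ell,\qquad E_\ell=\frac1m\int F(t)\overline{F(\lambda t)}\,e(-\ell t/m)\,dt.
\]
We have $\overline{f(xh(\lambda t))}=f_2(xa(\lambda)h(t))$ with $f_2(z)=\overline{f(za(\lambda)^{-1})}$. For $T\le N$, both $r(x,T)$ and $r(xa(\lambda),T)$ are $\gg(T/N)^2r$ by \eqref{rprop}. For $\ell\ne0$, Theorem \ref{twisted} thus bounds the corresponding unweighted integral over $[0,T]$ by $O(NMr^{-\kappa})$. Partial integration gives $E_\ell\ll Nr^{-\kappa}$. Integrating by parts four times instead gives $E_\ell\ll\frac NM(M/|\ell|)^4$. Using the first bound for $|\ell|\le M^2$,
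\[
\sum_{\ell\ne0}|E_\ell|\ll\frac NM(M^3r^{-\kappa}+M^{-2})\ll\frac N{M^2}.
\]
Now expand the square in \eqref{seminorm}. The terms $E_0$ add up to the integral defining $[F]^*_M$.
\end{proof}

\begin{lemma}\label{mellin}
The Mellin transform $\widetilde F(s)=\int F(t)t^{-is}\frac{dt}t$ satisfies, for all real $s$,
\[
\widetilde F(s)\ll\min\left(r^{-\kappa_1},N/|s|\right),\qquad\kappa_1=\beta^2\kappa/80.
\]
\end{lemma}
\begin{proof}
The second bound is integration by parts. Put $H=r^{\beta/5}$. For the first bound we may then assume $|s|\le NH$. Let $1\le U\le H$, replace $t$ by $t+u$ and average over $0\le u\le U$. Linearizing $s\log(t+u)$ in $u$ gives
\[
\widetilde F(s)\ll\frac1N\int_{NI}\left|\frac1U\int_0^Uf(xh(t+u))\,e\Big(-\frac{su}{2\pi t}\Big)du\right|dt+\frac{H^3}N.
\]
By Lemma \ref{windows}, $r(xh(t),U)\ge U^{1/2}$ except for a proportion $O(U^{-1/2})$ of the $t\le N$. Consider the remaining $t$. If $|s|\ge NH^{-\kappa/4}$, take $U=H$. Theorem \ref{twisted} with $f_1=1$ bounds the inner average by $O(H^{-\kappa/4})$. Otherwise take $U=H^{\kappa/8}$. The exponential is then $1+O(H^{-\kappa/8})$, and \eqref{equi} bounds the inner average by $O(H^{-\beta\kappa/16})$.
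\end{proof}

\begin{proof}[Proof of Proposition \ref{bilinear}]
There are three cases, depending on $N$. We take for $\eta$ the least of the three exponents obtained.

\smallskip
\emph{Case 1: $r\ge N^{1/(100B)}$.}
Take $Z_N=\{0\}$, $F_1=F$ and $M_0=r^{\kappa/(4B)}$. By Parseval, $\|F\|_W\ll N^{1/2}$, which is a bounded power of $M_0$.

Let $M_0\le M\le M_0^B$ and $\mathcal D(s)=\frac1M\sum_{M<m\le2M}b_mm^{is}$. By Plancherel's formula for the Mellin transform,
\[
\frac MN\int_0^{N/M}\Big|\frac1M\sum_mb_mF(mt)\Big|^2dt\le\frac1{2\pi}\int|\widetilde F(s)|^2|\mathcal D(s)|^2ds,
\]
and also $\int|\widetilde F|^2\ll1$. The range $|s|>N^3$ contributes $O(1/N)$ by Lemma \ref{mellin}. Let $q$ be the least integer with $M^q\ge N^3$. It is bounded in terms of $\Gamma$ and $B$. The mean value theorem for Dirichlet polynomials (Theorem 9.1 in \cite{ik}) gives
\[
\int_{|s|\le N^3}|\mathcal D(s)|^{2q}ds\ll M^{-q}\sum_{n\le(2M)^q}\tau_q(n)^2\ll(\log N)^{q^2}.
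\]
By H\"older's inequality and Lemma \ref{mellin},
\[
\int_{|s|\le N^3}|\widetilde F|^2|\mathcal D|^2\le\Big(\int|\widetilde F|^2\Big)^{1-\frac1q}\Big(\sup|\widetilde F|^2\int_{|s|\le N^3}|\mathcal D|^{2q}\Big)^{\frac1q}\ll r^{-\kappa_1/q}.
\]
Together with Lemma \ref{poisson} this proves \eqref{hyp}.

\smallskip
\emph{Expansion along closed horocycles.}
From now on let $r<N^{1/(100B)}$. Then $xa(N)$ lies far up in a cusp. By \eqref{cusp} we can write $x=\Gamma\sigma g$ with $\mathrm{Im}(ga(N).i)\asymp N/r$. For the bottom row $(c,d)$ of $g$ this means
\[
c^2N^2+d^2\asymp r.
\]
As $x$ is non-periodic, $c\neq0$. Set
\[
Z_N=\Big\{0,-\frac d{cN},\frac{2d}{cN}\Big\},\qquad\Delta=N^2|c|r^{-3/2}\ll\frac Nr.
\]
Put $D=ct+d$ and $\theta(t)=g.t$. For $t\in NI$, both $|ct+d|$ and $|ct-2d|$ are at least $\delta|c|N$, and hence $\gg|c|N+|d|$. So on $NI$,
\begin{equation}\label{sizes}
|D|\asymp|ct-2d|\asymp\sqrt r,\qquad\theta'=\frac1{D^2}\asymp\frac1r,\qquad|\theta''|=\frac{2|c|}{|D|^3}\asymp\frac\Delta{N^2}.
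\end{equation}
By \eqref{bruhat}, $F(t)=\Phi(\theta(t),t)$, where
\[
\Phi(u,t)=w(t/N)\,f\big(\Gamma\sigma h(u)a(D^{-2})v(c/D)\big)
\]
has period $1$ in $u$. Let $W_j(t)$, $j\in\mathbb{Z}$, be its Fourier coefficients in $u$.

We have $c/D\ll1/N$. So differentiating $f$ in $t$ applies an element of the Lie algebra of size $O(1/N)$, while differentiating in $u$ applies one of size $O(r)$ that does not depend on $u$. Hence
\[
\sum_j|W_j(t)|^2\ll1,\qquad W_j'(t)\ll\frac1N,\qquad W_j(t)\ll\Big(\frac r{|j|}\Big)^3\quad(j\ne0).
\]
Up to $O(1/N)$, the coefficient $W_0(t)$ is $w(t/N)$ times the average of $f$ over the closed horocycle of length $D^2$ through $z=\Gamma\sigma a(D^{-2})$. Since $r(z,D^2)\asymp r$, \eqref{equi} gives $W_0\ll r^{-\beta}$. Thus
\begin{equation}\label{expansion}
F=F_1+O(r^{-\beta}),\qquad F_1(t):=\sum_{0<|j|\le r^2}W_j(t)e(j\theta(t)).
\end{equation}
Let $\omega$ be the value of $\theta'$ at one point of $NI$ and write $W_j(t)e(j\theta(t))=V_j(t)e(j\omega t)$. By \eqref{sizes}, $V_j'\ll(1+|j|\Delta)/N$. Multiplication by $e(j\omega t)$ does not change $\|\cdot\|_W$, so \eqref{wiener} with $L=N$ gives
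\begin{equation}\label{wienerF}
\|F_1\|_W\ll r^4(1+\Delta).
\end{equation}

\smallskip
\emph{Case 2: $\Delta\le r^{50B}$.}
Take $M_0=r^{\kappa/(4B)}$ again. The first part of \eqref{hyp} follows from \eqref{wienerF}. For $M_0\le M\le M_0^B$, Lemma \ref{poisson} and \eqref{expansion} give
\[
[F_1]_M\le[F_1]^*_M+O(M^{-1/2}+r^{-\beta}).
\]
So we have to bound
\[
\frac1{MN}\int\Big|\sum_{M<m\le2M}\ \sum_{0<|j|\le r^2}b_mV_j(mt)e(jm\omega t)\Big|^2dt.
\]
Expand the square. The function $V_j(mt)\overline{V_{j'}(m't)}$ has total variation $O(r^{50B+2})$ and $\omega\asymp1/r$. So a term with $jm\neq j'm'$ has integral $O(r^{50B+3})$. There are $O(M^2r^4)$ such terms, and together they contribute $O(Mr^{50B+7}/N)=O(1/r)$.

Group the other terms by $\ell=jm$. By Cauchy--Schwarz they contribute at most
\[
\frac1{MN}\max_{1\le\ell\le2Mr^2}\tau_2(\ell)\sum_m\int\sum_j|V_j(mt)|^2dt\ll\frac{r^{o(1)}}M\ll M^{-1/2}.
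\]
This proves \eqref{hyp}.

\smallskip
\emph{Case 3: $\Delta>r^{50B}$.}
Now $\theta$ is so far from linear that we can treat each harmonic on its own. Take $M_0=\Delta^{1/(5B)}\ge r^{10}$. By \eqref{wienerF}, $\|F_1\|_W\ll\Delta^2=M_0^{10B}$.

Let $M_0\le M\le\Delta^{1/5}$, $0<|j|\le r^2$, and let $m\neq m'$ lie in $(M,2M]$. On the interval of those $k$ with $mk,m'k\in NI$, consider the phase $\phi(k)=j(\theta(mk)-\theta(m'k))$. With $\Theta(t)=t^2\theta''(t)$,
\[
\phi''(k)=\frac j{k^2}\big(\Theta(mk)-\Theta(m'k)\big),\qquad\Theta'(t)=\frac{2ct(ct-2d)}{D^4}.
\]
By \eqref{sizes}, $|\Theta'|\asymp\Delta/N$ on $NI$. The mean value theorem and $r\Delta\ll N$ give
\[
|\phi''|\asymp\lambda:=\frac{|j||m-m'|\Delta M}{N^2},\qquad\frac{\Delta M}{N^2}\le\lambda\ll\frac{M^2}\Delta.
\]
By van der Corput's second derivative test (Corollary 8.13 in \cite{ik}), the sum of $e(\phi(k))$ over any subinterval is
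\[
\ll\frac NM\lambda^{1/2}+\lambda^{-1/2}\ll\frac N{\sqrt\Delta}\le\frac N{M^2}.
\]
The weight $W_j(mk)\overline{W_j(m'k)}$ has variation $O(1)$ and can be inserted by partial summation. Estimating the terms $m=m'$ trivially, we get $[W_je(j\theta)]_M\ll M^{-1/2}$. Summing over $j$ gives $[F_1]_M\ll r^2M^{-1/2}\le M^{-1/4}$, which proves \eqref{hyp} in the last case.
\end{proof}

\section{Equidistribution along Friable Integers}\label{sec:proofs}
\begin{proof}[Proof of Theorem \ref{main}]
Let $A$ be the maximum of $8$, $A_0(\frac12)$ and $A_1(5,\eta(\Gamma,5))$. By uniform approximation we may take $f\in C_c^\infty(X)$. Subtracting the mean and rescaling, it is enough to treat smooth $f$ with $\|f\|\le1$ and $\int f\,d\mu_X=0$.

Suppose that along a sequence of admissible triples $(N,y,\chi)$ with $N\to\infty$,
\[
\mathcal E:=\frac1{\Psi(N,y)}\Big|\sum_{n\in S(N,y)}\chi(n)f(xh(n))\Big|\ge\eps>0.
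\]
Pass to a subsequence along which $\log\log N/\log y$ converges to some $\vartheta\ge0$. If $\vartheta>0$, take $B=5$ and note that $M_0^{\alpha-1}\to0$ by \eqref{alpha} whenever $M_0\to\infty$. If $\vartheta=0$, take $B$ large in terms of $\eps$ and note that $y$ eventually exceeds every fixed power of $\log N$.

Let $\eta$, $Z_N$ and $M_0$ be given by Proposition \ref{bilinear} for this $B$. In both cases, for large $N$ we have $y\ge(\log N)^{A_1(B,\eta)}$ and, by Lemma \ref{head},
\[
|S(N,y)\setminus S^*|\le\frac\eps3\Psi(N,y).
\]

Pass to a further subsequence along which the points of $Z_N$ converge in $[-\infty,\infty]$. Choose finitely many smooth functions $w_i\ge0$, each supported in a closed subinterval of $[0,1]$ that contains none of the limit points. We can arrange that $\sum_iw_i\le1$, with equality on $[0,1]$ outside five intervals of length $\delta'$. By \eqref{short}, if $\delta'$ is small, then at most $\frac\eps3\Psi(N,y)$ elements of $S(N,y)$ have $n/N$ in one of these five intervals. Hence
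\[
\mathcal E\le\frac{2\eps}3+\sum_i\frac1{\Psi(N,y)}\Big|\sum_{n\in S^*}\chi(n)w_i(n/N)f(xh(n))\Big|.
\]
Proposition \ref{bilinear} applies to each $w_i$ with a fixed $\delta>0$. By Proposition \ref{criterion}, each term of the sum over $i$ is $O(M_0^{-\eta/2})+o(1)=o(1)$. This contradicts $\mathcal E\ge\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Fix a positive integer $q$. For fixed $0<s<1$,
\[
\sum_{p\le y}\frac{\log p}{p^s-1}\ll_sy^{1-s}=o(\log N),
\]
so $\alpha(N/q,y)\to0$. Theorem 3 of \cite{ht} states that for $K\ge y\ge2$ and $1\le c\le y$,
\[
\Psi(cK,y)=c^{\alpha(K,y)}\Psi(K,y)\left(1+O\left(\frac{\log y}{\log K}+\frac{\log y}y\right)\right).
\]
With $K=N/q$ and $c=q$, this shows that a proportion $1-o(1)$ of the elements of $S(N,y)$ are multiples of $q$.

Fix a metric $d_X\le1$ inducing the topology of $X$. For $k\ge1$, let $\mathcal U_k$ be the open set of all $x$ such that
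\[
\frac1{\Psi(N,y(N))}\sum_{n\in S(N,y(N))}d_X(xh(n),x)<\frac1k\quad\text{for some }N\ge k.
\]
By the above, $\mathcal U_k$ contains every $x$ with $xh(q)=x$ for some positive integer $q$. This includes the closed horocycles through the points $\Gamma\sigma a(1/q)$, which equidistribute as $q\to\infty$ by \eqref{equi}. So each $\mathcal U_k$ is dense, and every $x$ in the residual set $\bigcap_k\mathcal U_k$ has $\delta_x$ as a limit measure. Finally, the periodic points form the meagre set of all $\Gamma\sigma h(u)a(s)$, with $\sigma$ one of the finitely many scaling matrices, and can be removed.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bsz} J. Bourgain, P. Sarnak and T. Ziegler, \emph{Disjointness of Moebius from horocycle flows}, in: From Fourier analysis and number theory to Radon transforms and geometry, Dev. Math. 28, Springer, 2013, 67--83.
\bibitem{bt} R. de la Bret\`eche and G. Tenenbaum, \emph{Propri\'et\'es statistiques des entiers friables}, Ramanujan J. 9 (2005), 139--202.
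\bibitem{tk} R. de la Bret\`eche and G. Tenenbaum, \emph{Entiers friables: in\'egalit\'e de Tur\'an--Kubilius et applications}, Invent. Math. 159 (2005), 531--588.
\bibitem{burger} M. Burger, \emph{Horocycle flow on geometrically finite surfaces}, Duke Math. J. 61 (1990), 779--803.
\bibitem{ds} S. G. Dani and J. Smillie, \emph{Uniform distribution of horocycle orbits for Fuchsian groups}, Duke Math. J. 51 (1984), 185--194.
\bibitem{ew} M. Einsiedler and T. Ward, \emph{Ergodic theory with a view towards number theory}, Springer, 2011.
\bibitem{fft} L. Flaminio, G. Forni and J. Tanis, \emph{Effective equidistribution of twisted horocycle flows and horocycle maps}, arXiv:1507.05147.
\bibitem{fkr} G. Forni, A. Kanigowski and M. Radziwi\l\l, \emph{Horocycle flows at product of two primes}, arXiv:2409.16687.
\bibitem{harper} A. J. Harper, \emph{Minor arcs, mean values, and restriction theory for exponential sums over smooth numbers}, Compos. Math. 152 (2016), 1121--1158.
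\bibitem{ht} A. Hildebrand and G. Tenenbaum, \emph{On integers free of large prime factors}, Trans. Amer. Math. Soc. 296 (1986), 265--290.
\bibitem{ik} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{lmw} E. Lindenstrauss, A. Mohammadi and Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, arXiv:2211.11099.
\bibitem{margulis} G. Margulis, \emph{Problems and conjectures in rigidity theory}, in: Mathematics: frontiers and perspectives, Amer. Math. Soc., 2000, 161--174.
\bibitem{mw} L. Matthiesen and M. Wang, \emph{Smooth numbers are orthogonal to nilsequences}, arXiv:2211.16892.
\bibitem{ratner83} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983), 277--313.
\bibitem{ratner87} M. Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems 7 (1987), 267--288.
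\bibitem{su} P. Sarnak and A. Ubis, \emph{The horocycle flow at prime times}, J. Math. Pures Appl. 103 (2015), 575--618.
\bibitem{shah} N. A. Shah, \emph{Limit distributions of polynomial trajectories on homogeneous spaces}, Duke Math. J. 75 (1994), 711--732.
\bibitem{streck} L. Streck, \emph{Non-concentration of primes in $\Gamma\backslash PSL_2(\mathbb{R})$}, arXiv:2303.07781.
\bibitem{streck2} L. Streck, \emph{On equidistribution of polynomial sequences in quotients of $PSL_2(\mathbb{R})$}, preprint, 2023.
\bibitem{strom} A. Str\"ombergsson, \emph{On the deviation of ergodic averages for horocycle flows}, J. Mod. Dyn. 7 (2013), 291--328.
\bibitem{tv} J. Tanis and P. Vishe, \emph{Uniform bounds for period integrals and sparse equidistribution}, arXiv:1501.05228.
\bibitem{venkatesh} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010), 989--1094.
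\end{thebibliography}
\end{document}
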